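\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\g}{{\bf g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title[The boundary of the extremal cone]
{The boundary of the extremal cone of a projective bundle over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a direct sum of stable bundles over a curve of genus $\ge 2$.
Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman proved that the
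K\"ahler classes $\Omega_k$ on $P(E)$ contain extremal metrics for $k$ larger
than some $k_0$. They conjectured that existence in any class is decided by
piecewise linear convex functions on the momentum simplex. We determine the
threshold asymptotically when the summands have large rank, and we disprove the
conjecture. For seven summands of suitable ranks, an open cone of slopes and
every curve of large genus, the threshold class is destabilized by an
essentially unique convex function, which is not piecewise linear. We deduce
that there are projective bundles over a curve with a relatively K-stable
K\"ahler class containing no extremal metric.
\end{abstract}
\maketitle

\section{Introduction}

A K\"ahler metric on a compact complex manifold is {\it extremal}, in the sense
of Calabi~\cite{Cal}, when the gradient of its scalar curvature is holomorphic.
The Yau--Tian--Donaldson conjecture compares the existence of such a metric
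with relative K-stability, defined by Sz\'ekelyhidi~\cite{Sz} for polarizations
and by Dervan~\cite{Der} for arbitrary K\"ahler classes. Several
correspondences with stronger, uniform, notions of stability are now
theorems~\cite{BJ,DZ,T1,T2}. The reasons for imposing uniformity on general
manifolds go back to an example fibred over a product of curves~\cite{ACGT0};
see \cite{T2} for references to later work of Hattori and of Liu.

Our subject is the manifold $M=P(E)$, where $E$ is a holomorphic vector bundle
over a single compact curve $\Sigma$ of genus $\g\ge2$. Up to scale, its
K\"ahler classes are of the form
$\Omega_k=2\pi c_1({\mathcal O}(1)_E)+k[\omega_\Sigma]$, where $\omega_\Sigma$
has area $2\pi$. Apostolov, Calderbank, Gauduchon and
T\o nnesen-Friedman~\cite{ACGT} showed that $M$ has a K\"ahler metric of
constant scalar curvature exactly when $E$ is polystable. They also found a
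$k_0$ such that, for $k>k_0$, the class $\Omega_k$ is extremal (i.e.\ contains
an extremal metric) exactly when $E=E_0\oplus\dots\oplus E_\ell$ with all $E_i$
stable. Apostolov and Keller~\cite{AK} proved that this splitting is necessary
in every class. It remains to find the best $k_0$, and to understand what
happens there.

Let $r_i$ and $\mu_i$ be the rank and slope of $E_i$, and $r=\sum r_i$. Then
$\Omega_k$ is K\"ahler for $k>\max\mu_i$. Let
$\Delta=\{x\in\R^{\ell+1}:x_i\ge0,\ \sum x_i=1\}$, with interior $\Delta^0$. We
identify a vector $u\in\R^{\ell+1}$ with the affine function
$u(x)=\sum u_ix_i$, and set $p=k-\mu(x)$ and $v=\prod x_i^{r_i-1}$. The
analogue of Donaldson's toric functional~\cite{Do} introduced in \cite{ACGT} is
\begin{equation}\label{Fk}
\cF_k(f)=\int_{\partial\Delta}fpv\,d\sigma+\int_\Delta f\Bigl(\sum_i
\frac{r_i(r_i-1)}{x_i}-\frac{2\g-2}{p}-L\Bigr)pv\,dx .
\end{equation}
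Here $dx$ and $d\sigma$ are the lattice measures, and $L$ is the affine
function for which $\cF_k$ annihilates affine functions. A convex function is
{\it piecewise linear} if it is the maximum of finitely many affine functions,
with arbitrary real coefficients. For projective bundles,
\cite[Conjecture~2]{ACGT} predicts the following.

\begin{conj}
The class $\Omega_k$ is extremal if and only if $\cF_k(f)>0$ for every
piecewise linear convex function $f$ which is not affine.
\end{conj}

This holds for $\ell=1$, where the threshold is explicit~\cite{ACGT0}. For
general $\ell$, the best result we know is the uniform version below. It is
due to Jubert~\cite{J1} for sums of line bundles, and to Jubert and
Yin~\cite[Theorem~A]{JY}, \cite[Corollary~A]{J2} in general. It is the only
result on extremal metrics that our proofs use.

\begin{thmA}
The class $\Omega_k$ is extremal if and only if there is $\lambda>0$ such that
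\[
\cF_k(f)\ge\lambda\inf\Bigl\{\int_\Delta(f-A)pv\,dx:\ A\text{ affine},\
A\le f\Bigr\}
\]
for all continuous convex functions $f$ on $\Delta$.
\end{thmA}

(The references take $f$ smooth on $\Delta^0$, which is equivalent by uniform
approximation.) Sufficient conditions for this inequality are given in
\cite{DJ,J2}. Our first result locates the threshold when the ranks are large.
If the slopes are not all equal, put
\[
\Gamma(k)=(k-\mu(E))^2\inf_{x\in\Delta^0,\ \mu(x)\neq\mu(E)}
\frac{k-\mu(x)}{(\mu(x)-\mu(E))^2}\Bigl(\sum_i\frac{r_i^2}{x_i}-r^2\Bigr).
\]
This is an increasing function of $k$.

\begin{thm}\label{th:asymptotic}
Given $\ell\ge1$ and $\eta\in(0,1)$, the following holds for all sufficiently
large $r$, uniformly in the genus and the slopes. Suppose that $r_i\ge\eta r$
for all $i$, that the slopes are not all equal, and that
$k-\max\mu_i\ge\eta(k-\min\mu_i)$. Then $\Omega_k$ is extremal if
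$2\g-2\le(1-\eta)\Gamma(k)$, and is not extremal if
$2\g-2\ge(1+\eta)\Gamma(k)$.
\end{thm}

Our main result concerns the threshold class itself.

\begin{thm}\label{th:main}
There are positive integers $r_0,\dots,r_6$ and a non-empty open cone in $\R^7$
with the following property. Let $\mu$ be a point of this cone with
$r_i\mu_i\in\Z$, and let $\Sigma$ be any curve whose genus is large enough in
terms of $\mu$. Let $E_i$ be any stable bundles over $\Sigma$ of ranks $r_i$
and slopes $\mu_i$. Then there is $k_0>\max\mu_i$ such that, on
$P(E_0\oplus\dots\oplus E_6)$,
\begin{enumerate}
\item $\Omega_k$ is extremal for every $k>k_0$, but $\Omega_{k_0}$ is not;
\item $\cF_{k_0}\ge0$ on continuous convex functions, with equality exactly on
the functions $tf_0+A$ with $t\ge0$ and $A$ affine, where $f_0$ is a convex
function which is not piecewise linear.
\end{enumerate}
In particular the Conjecture is false for projective bundles over a curve.
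\end{thm}

A footnote in \cite{ACGT}, following \cite{Do}, allows that a larger space of
convex functions might be needed for general toric bundles.
Theorem~\ref{th:main} shows that it is needed already for projective bundles
over a curve, and for an open set of slopes. For sums of line bundles we can
control all equivariant test configurations.

\begin{thm}\label{th:K}
In Theorem~\textup{\ref{th:main}} take the $\mu_i$ to be integers, and replace
each $E_i$ by a direct sum of $r_i$ line bundles of degree $\mu_i$. On the
resulting projective bundle, $\Omega_{k_0}$ contains no extremal metric but is
relatively K-stable in the sense of \textup{\cite{Der}}. That is, for the
maximal torus $\T$ acting diagonally, every $\T$-invariant K\"ahler test
configuration has non-negative relative Donaldson--Futaki invariant, and the
invariant is positive if the projection of the configuration orthogonal to $\T$
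has positive norm.
\end{thm}

\begin{rem}
The ranks in Theorem~\ref{th:main} are large and are not computed. We do not
claim that $k_0$ is rational, so the relative Yau--Tian--Donaldson conjecture
for {\it polarized} projective bundles over a curve is not decided here. A
consequence for polarizations is given in Section~\ref{s:further}.
\end{rem}

The method is as follows. For large ranks, $\cF_k$ is integration against a
density approximately proportional to $Qe^{-NI}$, with $Q$ and $I$ explicit and
$N$ large. Theorem~\ref{th:asymptotic} says that stability is governed by the
sign of $Q$. At the threshold, a zero of $Q$ produces a crease tangent to a
level set of $I$. In Section~\ref{s:model} we find slopes for which two such
creases cross and one of them is very degenerate, and we prove a positivity
criterion for the regions they bound. In Section~\ref{s:main} we open the
degenerate crease into a continuous fan of creases. The idea of cutting a
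polytope into pieces on which the functional annihilates affine functions comes
from Donaldson~\cite{Do} and Sz\'ekelyhidi~\cite{Sz2}. The differential
equation of the fan is obtained in the way one finds singular arcs in control
theory.

\section{Proof of Theorem~\ref{th:asymptotic}}\label{s:laplace}

\subsection{Normalization}
Put $N=\sum(r_i-1)$, $\rho^N_i=(r_i-1)/N$ and $I_N=-\sum\rho_i^N\log x_i$, so
that $v=e^{-NI_N}$. Asymptotic statements refer to sequences along which
$N\to\infty$, $\rho^N\to\rho\in\Delta^0$, and all other parameters converge. We
set $I=-\sum\rho_i\log x_i$. The letters $c,C$ denote positive constants
independent of $N$.

A signed measure is {\it balanced} if it annihilates affine functions. A convex
function $f$ is {\it normalized at} $y$ if $f\ge f(y)=0$. Convex functions on
$\Delta$ are assumed continuous. We often use the following elementary fact: on
a compact convex set, a non-negative convex function, its gradient and the mass
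of its hessian are bounded by a constant times the integral of the function
over a given surrounding shell.

For $u\in\R^{\ell+1}$ and $\eps,\kappa\in\R$ with $1+\eps u>0$ on $\Delta$,
consider the measure
\[
F=F_{u,\eps,\kappa}=qv\,dx,\qquad
q=(1+\eps u)\Bigl(\sum_i\frac{r_i(r_i-1)}{N^2x_i}-L\Bigr)-\kappa u^2,
\]
where $u$ stands for $u(x)$, and the affine function $L$ now makes $F$
balanced. Suppose $\mu=\bar\mu-Du$, with constants $D>0$ and $\bar\mu<k$. When
all $r_i\ge2$ the boundary term in \eqref{Fk} vanishes, and the identity
$(1+\eps u)^{-1}=1-\eps u+\eps^2u^2/(1+\eps u)$ gives
\begin{equation}\label{scaling}
\cF_k=(k-\bar\mu)N^2F_{u,\eps,\kappa},\qquad \eps=\frac D{k-\bar\mu},\qquad
\kappa=\frac{(2\g-2)\eps^3}{DN^2}.
\end{equation}
We always arrange that $u(\rho)=0$ in the limit.

\subsection{Laplace's method}
For the probability measure proportional to $v\,dx$, the moments of $x-\rho^N$
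of orders one and two are $O(N^{-1})$, and those of orders three and four are
$O(N^{-2})$. Moreover $N$ times the covariance has a non-degenerate limit.
Inserting the Taylor expansion of $q$ in the equations defining $L$, we find
that $q$ and $dq$ are $O(1/N)$ at $\rho^N$. Hence
\[
q\longrightarrow Q=(1+\eps u)\chi-\kappa u^2,\qquad
\chi=\sum\frac{\rho_i^2}{x_i}-1=\sum\frac{(x_i-\rho_i)^2}{x_i},
\]
locally smoothly on $\Delta^0$, and smoothly in the parameters. Also $q\ge1$ on
a fixed neighbourhood of $\partial\Delta$. Given $j$, $t$ and $\eta>0$, for
large $N$ the extension of $qv$ by zero is of class $C^j$, and
\begin{equation}\label{tail}
\text{its derivatives of order $\le j$ are $O(e^{-N(t-\eta)})$ on $\{I\ge t\}$.}
\end{equation}

For $y\in\Delta^0\setminus\{\rho\}$, put
\[
a_y(x)=dI_N(y)(x-y)=1-\sum\rho_i^Nx_i/y_i,\qquad W(y)=\int_\Delta(a_y)_+v\,dx .
\]
The map $y\mapsto\{a_y=0\}$ is a local diffeomorphism to the space of
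hyperplanes. Choose a vector $n$ with $da_y(n)>0$, and substitute
\begin{equation}\label{blowup}
x=y+sn/N+z/\sqrt N,\qquad z\in\ker da_y .
\end{equation}
Then $v(x)/v(y)$ tends to an exponential in $s$ times a gaussian in $z$. Let
$\gamma_y$ be the corresponding gaussian probability measure. The terms of
order $N^{-1/2}$ in the expansions are odd in $z$. So Laplace's method gives,
locally uniformly in $y$,
\begin{equation}\label{W}
W\asymp N^{-(\ell+3)/2}v(y),\qquad \int_{a_y>0}v\,dx\asymp NW,\qquad
\int_{a_y>0}(x-y)v\,dx=O(W).
\end{equation}
For $h(y)=F((a_y)_+)/W(y)$ it gives
\begin{equation}\label{h-q}
\begin{gathered}
h-q=O(1/N)\quad\text{with all derivatives, in $y$ and in the parameters},\\
N(h-q)(y)=\tfrac12\int\Hess q(y)(z,z)\,d\gamma_y+O(|dq(y)|)+o(1).
\end{gathered}
\end{equation}
To obtain the derivatives, cut off near $y$ and differentiate in the variables
\eqref{blowup}. The remainder is exponentially small relative to $W$ by
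\eqref{tail}, since $y$ is the unique minimum of $I_N$ on $\{a_y\ge0\}$.

\subsection{A gaussian inequality}

\begin{lemma}\label{l:gauss}
Let $\gamma$ be a centred non-degenerate gaussian probability measure on
$\R^d$, $P$ a positive definite quadratic form, and $t\in[0,1]$. Let $\nu_n$ be
signed measures on convex sets exhausting $\R^d$, non-negative outside a fixed
ball, whose densities converge locally uniformly to that of
$\nu=\bigl(t+(1-t)(P-\gamma(P))\bigr)\gamma$. Then there is $c>0$ such that,
for large $n$, we have $\nu_n(f)\ge c|\nu_n|(f)$ for all convex $f$ normalized
at $0$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are normalized $f_n$ with
$|\nu_n|(f_n)=1$ and $\limsup\nu_n(f_n)\le0$. They are locally bounded, so we
may assume that they converge locally uniformly to a normalized $f$. By Fatou's
lemma, $|\nu|(f)\le1$ and $\nu(f)\le0$. Now
$(P-\gamma(P))\gamma=\sum P'_{ij}\partial_i\partial_j\gamma$ with $P'$ positive
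definite, so
\[
\nu(f)=t\gamma(f)+(1-t)\int\gamma\sum P'_{ij}\partial_i\partial_jf .
\]
This forces $f=0$. The negative parts of the $\nu_n$ are supported in a fixed
ball, so $\nu_n(f_n)\to1$, a contradiction.
\end{proof}

\begin{lemma}\label{l:centre}
Suppose $\Hess Q(\rho)>0$. Let $S$ be a Borel set which contains a fixed
neighbourhood of $\rho$, and lies in a fixed closed set on which $Q>0$ except
at $\rho$. For large $N$, we have $F(1_Sf)\ge c|F|(1_Sf)$ for all convex $f$
normalized at $\rho^N$.
\end{lemma}
\begin{proof}
The functions $Nq(\rho^N+z/\sqrt N)$ converge to $P-\gamma(P)$, where
$P=\frac12\Hess Q(\rho)$ and $\gamma$ is the limiting gaussian. (The constant
term is determined by $F(1)=0$.) As $q$ is uniformly convex near $\rho$, it is
positive on $S$ outside a ball of radius $C/\sqrt N$ about $\rho^N$. Apply
Lemma~\ref{l:gauss}.
\end{proof}

We now prove Theorem~\ref{th:asymptotic} by considering a sequence of
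counterexamples with $r\to\infty$. In \eqref{scaling} take $\bar\mu=\mu(E)$ and
$D=\max|\mu_i-\bar\mu|$. Then $\max|u_i|=1$ and $\eta\le1+\eps u_i\le1/\eta$,
so we may assume that $r_i/r$, $u$ and $\eps$ converge. Put
$\kappa^*(\rho,u,\eps)=\inf(1+\eps u)\chi/u^2$. In polar coordinates about
$\rho$, the reciprocal of this quotient extends continuously to radius zero,
and it tends to $0$ at $\partial\Delta$. So $\kappa^*$ is positive, finite and
continuous. By \eqref{scaling},
\[
\kappa/\kappa^*\bigl((r_i/r),u,\eps\bigr)=(r/N)^2(2\g-2)/\Gamma(k).
\]

In the first case of the theorem, we may assume that $\kappa$ converges, and
then $Q\ge\eta(1+\eps u)\chi$. Lemma~\ref{l:centre} applies with $S=\Delta$.
Since $q\ge1$ near $\partial\Delta$, for each $N$ the quantity $|F|(f)$
dominates a multiple of $\int fpv\,dx$ on non-negative convex functions. Thus
$\Omega_k$ is extremal by Theorem~A.

In the second case, let $\kappa'$ be $1+\eta/2$ times the limit of $\kappa^*$,
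so that eventually $\kappa\ge\kappa'$. Choose $y$ with
$(1+\eps u)\chi<\kappa'u^2$ at $y$. By \eqref{h-q},
$F_{u,\eps,\kappa'}((a_y)_+)<0<F_{u,\eps,0}((a_y)_+)$ for large $N$. As $F$ is
affine in $\kappa$, we get $\cF_k((a_y)_+)<0$, and $\Omega_k$ is not extremal.
In both cases we have a contradiction. \qed

\section{A degenerate model and foliations by hyperplanes}\label{s:model}

Suppose that $\Hess Q$ is positive definite on $\ker dI$ at a critical point
$y^*\neq\rho$ of $Q$. If $h$ is close to $Q$ and $y$ is close to $y^*$, then
for small $|m|$ the function $h$ has a unique minimum $y(m)$ near $y^*$ on the
level set $\{I_N=I_N(y)+m\}$. We call $y(m)$ the {\it valley} of $h$, and
$\theta(m)=h(y(m))$ its {\it profile} based at $y$. We write $\theta_i$ for the
Taylor coefficients of $\theta$ at $0$. When $h=Q$ we use $I$ in place of
$I_N$, here and in the definition of $a_y$.

\subsection{The choice of slopes}

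\begin{prop}\label{p:model}
For $\ell=6$ there are $\rho\in\Delta^0$ and $u^0\in\R^7$, with $u^0(\rho)=0$,
such that $Q=\chi-3(u^0)^2$ has the following properties.
\begin{enumerate}
\item[(a)] $Q\ge0$, and it has exactly three zeros $\rho,x^1,x^2$. Its hessian
is positive definite at $\rho$ and $x^2$, and on $\ker dI$ at $x^1$. The
profile based at $x^1$ vanishes to order exactly six.
\item[(b)] The functions $a^j=a_{x^j}$ satisfy $a^1(x^2)<0$ and $a^2(x^1)<0$,
and are both positive at some point of $\Delta$.
\item[(c)] If $y(m)$ is the valley through $x^1$, then
$\frac d{dm}a_{y(m)}|_{m=0}<0$ on $\Delta\cap\{a^1=0\}$.
\item[(d)] For a variation $\dot u$ with $\dot u(\rho)=0$, put
$\dot Q=-6u^0\dot u$. If $\dot Q(x^2)=0$ and $\dot Q(y(m))=O(m^5)$, then
$\dot u=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We write $u$ for $u^0$, and regard the $u_i$ and $\rho_i$ as the nodes and
weights of a quadrature rule. Put
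\[
G_\tau(t)=\sqrt{1-2\tau t+\tau^2},\qquad
R(\tau)=\sum\rho_iG_\tau(u_i)-1-\tau^2/3 .
\]
Note that $\frac12\int_{-1}^1G_\tau\,dt=1+\tau^2/3$ for $|\tau|\le1$.

\smallskip
{\it Five nodes.} Start with the five-point Gauss--Legendre rule. Since
$\partial_t^{10}G_\tau$ is a negative multiple of $\tau^{10}G_\tau^{-19}$, the
error formula for this rule shows that $R/\tau^{10}$ is positive on $[-1,1]$.
The coefficient of $\tau^j$ in $G_\tau(t)$ is a polynomial in $t$ of degree
exactly $j$. By Hermite interpolation, the $9$-jet of $R$ at $0$ therefore has
invertible differential with respect to the ten nodes and weights. Set
$\tau_1=-s$, $\tau_2=2s$, and
\[
\Pi(\tau)=\tau^2(\tau-\tau_1)^6(\tau-\tau_2)^2 .
\]
The remainder of $R$ on division by $\Pi$ depends smoothly on $s$, and is the
$9$-jet when $s=0$. So for small $s>0$ the implicit function theorem gives a
nearby rule for which $R=\Pi R_1$, with $R_1>0$ on $[-1,1]$.

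Take also the nodes $\pm1$. Form the $7\times7$ matrix whose entries, for each
of the seven nodes $t$, are the values of $1/G_\tau(t)$ at $\tau=0,\tau_2$ and
its $4$-jet at $\tau_1$. This matrix is invertible for small $s$, because the
corresponding divided differences tend, as $s\to0$, to the Legendre polynomials
of degrees $0,\dots,6$ in $t$. Fix such an $s$.

\smallskip
{\it Two more nodes.} Choose $\tau_*<1$ close to $1$, and then $\eta>0$ small.
Add the nodes $u_\pm=\pm1+\eta$, with positive weights that are smaller still.
Readjust the five old nodes and weights so that $R$ remains divisible by $\Pi$.
Then $R/\Pi>0$ on $[-\tau_*,\tau_*]$, and the matrix above remains invertible.
The equations $R(0)=R'(0)=0$ say that $\rho\in\Delta^0$ and $u(\rho)=0$.

\smallskip
{\it The zeros of $Q$.} By Cauchy--Schwarz,
\[
\sum\frac{\rho_i^2}{x_i}\ge
\frac{\bigl(\sum\rho_i\sqrt{1+\eta\mp u_i}\bigr)^2}{1+\eta\mp u(x)} .
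\]
For the five-point rule and $\eta=0$, the numerator is
$\frac12(\frac43+R(\pm1))^2>\frac89$. On the other hand
$(1-t)(1+3t^2)=\frac89-\frac19(3t-1)^3\le\frac89$ for $t\ge\frac13$. With the
choices above it follows that $Q>0$ wherever $3|u(x)|\ge\tau_*$. Elsewhere we
take $\tau=3u(x)$ in the identity
\begin{equation}\label{sos}
Q(x)=\sum x_i\bigl(G_\tau(u_i)-\rho_i/x_i\bigr)^2+2R(\tau)
-\tfrac13(\tau-3u(x))^2 .
\end{equation}
Thus $Q\ge0$, and a zero of $Q$ must be the point $(\rho_i/G_\tau(u_i))_i$ for
some $\tau\in\{0,\tau_1,\tau_2\}$. Differentiating $R$ gives
\[
\sum\frac{\rho_i}{G_\tau(u_i)}=1+\frac{R-2\tau R'}{1-\tau^2},\qquad
\sum\frac{\rho_iu_i}{G_\tau(u_i)}=\frac\tau3+O(|R|+|R'|).
\]
So these three points, which we call $\rho,x^1,x^2$, lie in $\Delta$ and are
zeros of $Q$. The hessian of $Q$ is positive definite on $\ker du$, where it
equals that of $\chi$. Since $Q\ge2R(3u)$, it is positive definite at $\rho$
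and $x^2$.

Let $\hat y(\tau)\in\Delta$ be proportional to $(\rho_i/G_\tau(u_i))_i$. Since
$G_\tau(u_i)^2+2\tau u_i$ is independent of $i$, the formulae above give
\begin{equation}\label{almost}
dQ(\hat y(\tau))=O((\tau-\tau_1)^5),\qquad
Q(\hat y(\tau))=2R(\tau)+O((\tau-\tau_1)^{10}).
\end{equation}
In particular $\hat y'(\tau_1)$ spans the kernel of $\Hess Q(x^1)$.

\smallskip
{\it The hyperplanes.} Put $\psi_\tau(t)=(1-G_\tau(t))/\tau$, and
$\psi_\tau(x)=\sum x_i\psi_\tau(u_i)$ for $x\in\Delta$. Then
$a^j=\tau_j\psi_{\tau_j}$ and
$a_{\hat y(\tau)}=\tau\psi_\tau+O((\tau-\tau_1)^5)$. For $|t|<1$ we have
$|\psi_\tau(t)|<1$, and
\[
\partial_\tau\psi_\tau(t)=\frac{1-\tau t-G_\tau}{\tau^2G_\tau}<0,
\quad\text{because}\quad G_\tau^2=(1-\tau t)^2+\tau^2(1-t^2).
\]
Also $\psi_\tau(u_\pm)=\pm1+\eta/(1\mp\tau)+O(\eta^2)$. Consider the edge of
$\Delta$ joining the two new vertices. At its point with coordinates
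$x_\pm=(1\pm\eta\zeta)/2$, for bounded $\zeta$, we get
\begin{equation}\label{edge}
\psi_\tau=\eta\bigl(\zeta+(1-\tau^2)^{-1}\bigr)+O(\eta^2),
\end{equation}
and this may be differentiated in $\tau$.

We claim that $\partial_\tau\psi_\tau<0$ on $\Delta\cap\{\psi_\tau=0\}$ when
$\tau=\tau_1$. It is enough to check this on the edges of $\Delta$. It is clear
on edges not involving $u_+$. On an edge joining $u_+$ to an old node, the old
node has coordinate at least $\frac12$, while $u_+$ contributes $O(\eta)$. On
the remaining edge it follows from \eqref{edge}, since $\tau_1<0$.

Thus $\partial_\tau a_{\hat y(\tau)}|_{\tau_1}$ has no zero on
$\Delta\cap\{a^1=0\}$. Its value at $x^1$ is $-dI(\hat y'(\tau_1))$, so
$\hat y$ is transverse to the level sets of $I$. By \eqref{almost}, $\hat y$
agrees with the valley up to $O(m^5)$. This proves (a) and (c).

Since $|\tau_1|<|\tau_2|$, we can choose $\zeta$ in \eqref{edge} so that
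$\psi_{\tau_1}<0<\psi_{\tau_2}$; then $a^1,a^2>0$. The functions $G_{\tau_1}$
and $1/G_{\tau_2}$ are both increasing, so Chebyshev's sum inequality gives
\[
1-a^1(x^2)=\sum\rho_iG_{\tau_1}(u_i)/G_{\tau_2}(u_i)\ge1+\tau_1^2/3 .
\]
Similarly $a^2(x^1)<0$, and (b) follows. Finally $u(x^j)=\tau_j/3\ne0$, so the
hypotheses of (d) say that $(\rho_i\dot u_i)_i$ is in the kernel of our
$7\times7$ matrix.
\end{proof}

Until the end of Section~\ref{s:main} we fix these $\rho$ and $u^0$, and a
sequence of rank vectors with $\rho^N\to\rho$. The parameter $u$ is restricted
to the six-dimensional space $\{u(\rho)=0\}$. Unless stated otherwise,
$(u,\eps,\kappa)\to(u^0,0,3)$.

\subsection{The two sides of a crease}\label{s:sides}
For affine functions $a,w,A$, put
\[
\Psi(a,w)=F(a_+1_{w>0}),\qquad V(a,w)(A)=F(A\,1_{a>0,\,w>0}).
\]
Thus $V$ is the differential of $\Psi$ in $a$. Where $da$ and $dw$ are
independent, an affine change of variables shows that $\Psi$ is as smooth as
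$qv$.

Let $j\in\{1,2\}$ and $y\to x^j$. If $j=2$, take $w=1$. If $j=1$, let $w$
converge to a function which is positive at $x^1$ and whose differential is
independent of $da^1$. We call the pair $(y,w)$ {\it admissible} if
$V(a_y,w)=O(e^{-N(I(x^j)+c)})$ for some $c>0$. Put
\begin{equation}\label{h}
h(y')=\frac{\Phi(a_{y'})}{W(y')},\qquad \Phi(a)=\Psi(a,w)-V(a_y,w)(a).
\end{equation}
By \eqref{tail}, on a fixed neighbourhood of $x^j$ this function differs from
$F((a_{y'})_+)/W(y')$ by an exponentially small amount, with derivatives. So it
satisfies \eqref{h-q}. We call its profile based at $y$ the {\it profile of
the pair}. Since $h$ and $dh$ vanish at $y$, we have $y(0)=y$ and
$\theta_0=\theta_1=0$. Write $a_m=a_{y(m)}$ and $W=W(y(m))$; a dot denotes
$d/dm$.

Fix a small ball $B$ about $x^j$, and then a much smaller $m_1>0$. For
$|m|\le m_1$ define subsets $S_m$ of $\Delta$ as follows.
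\begin{itemize}
\item If $j=1$, let $S_m=\{a_m>0,\ w>0\}$.
\item If $j=2$, let $S_0$ be any Borel subset of $\{a_0>0\}$ which agrees with
it in $B$, and let $S_m=(B\cap\{a_m>0\})\cup(S_0\setminus B)$.
\end{itemize}
These sets decrease as $m$ increases. For $j=1$ this is
Proposition~\ref{p:model}(c), and for $j=2$ it follows from
$\dot a_m(y(m))=-1$. The measure $F_m=-\frac d{dm}(1_{S_m}F)$ has density
$|\dot a_m|qv/|da_m|$ on a convex subset of $\{a_m=0\}$, which we call a
{\it leaf}.

We work on one side of $m=0$ at a time, and assume that $\theta>0$ on that side
for $0<|m|\le m_1$. For $j=2$ this is automatic, and $\theta\asymp m^2$. The
extension of $\theta$ by zero to the other side is non-negative and has bounded
second derivative, so $\dot\theta^2\le C\theta$ for $|m|\le m_1/2$. If $f$ is
normalized at $y(m)$, let $\|f\|_m$ be its supremum on the disc of radius
$N^{-1/2}$ about $y(m)$ in the leaf.

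\begin{lemma}\label{l:leaf}
Let $m=0$, or let $m$ be on the chosen side with $|m|\le m_1/2$. For large $N$,
uniformly in $m$, every convex $f$ normalized at $y(m)$ satisfies
\[
F_m(f)\ge c|F_m|(f)\ge c'NW(1+N\theta)\|f\|_m .
\]
\end{lemma}
\begin{proof}
At $y(m)$, the derivative of $h$ along the leaf vanishes. By \eqref{h-q}, that
of $q$ is $O(1/N)$, and $|dq|\le C(\sqrt\theta+1/N)$. Using \eqref{h-q} again,
for bounded $z$ tangent to the leaf,
\[
Nq(y(m)+z/\sqrt N)=N\theta+P(z)-\gamma_{y(m)}(P)+o(1+N\theta),
\]
where $P=\frac12\Hess q(y(m))$. On the leaf, $q$ is uniformly convex inside $B$
and positive outside $B$, so it is positive for $|z|\ge C$. The integral of $v$
over the leaf is $\asymp N^2W$. Hence any sequence of the measures $F_m$,
written in the variable $z$ and divided by suitable factors
$\asymp NW(1+N\theta)$, has a subsequence to which Lemma~\ref{l:gauss} applies.
This gives the first inequality. The second follows from convexity.
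\end{proof}

The leaves need not be balanced. We correct for this by subtracting from $f$ an
affine function depending on $m$. Fix $n$ with $dI(x^j)(n)>0$, and parametrize
the hyperplane $\{a_m=0\}$ by
\[
\hat x(m,\zeta)=y(m)+\zeta+l_m(\zeta)n,\qquad\zeta\in\ker dI(x^j),
\]
where $l_m$ is linear. Both $l_m$ and $\dot l_m$ are bounded. Let
$\varphi(\zeta)$ be the probability density proportional to
$(\eta^2/N-|\zeta|^2)_+$, where $\eta$ is a small constant. For smooth convex
$f$, define
\[
A_m(x)=\int\bigl[f(\hat x)+df_{\hat x}(x-y(m))\bigr]\varphi\,d\zeta .
\]
For affine $A$, put $V_m(A)=F(1_{S_m}A)-F(1_{S_0}A)$. Thus $V_0=0$ and
$\dot V_m=-F_m$.

\begin{lemma}\label{l:diff}
If $\eta$ is small, then $m_0$ is small, and then $N$ is large, we have
\[
F_m(f-A_m)+V_m(\dot A_m)\ge
cW\theta\int\operatorname{tr}(\Hess f)(\hat x)\,\varphi\,d\zeta
\]
for all smooth convex $f$ and all $m$ on the chosen side with $|m|\le m_0$.
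\end{lemma}
\begin{proof}
Adding an affine function to $f$ adds the same function to every $A_m$. So, for
a given $m$, we may assume $f$ normalized at $y(m)$. By convexity,
$0\le A_m(y(m))\le C\eta\|f\|_m$, and the gradient of $A_m$ along the leaf is
at most $C\sqrt N\|f\|_m$. The limit measures in the proof of
Lemma~\ref{l:leaf} are even, and the tails are uniformly gaussian. Therefore
$|F_m(A_m)|\le(C\eta+o(1))NW(1+N\theta)\|f\|_m$. We fix $\eta$ so that this is
at most half the lower bound in Lemma~\ref{l:leaf}. Write $H=\Hess f(\hat x)$
and $H_n=H(n,n)$, and let $H_t$ be the trace of $H$ along the leaf. Then
\begin{equation}\label{gain}
F_m(f-A_m)\ge cNW\|f\|_m\ge c'W\int H_t\,\varphi\,d\zeta .
\end{equation}

Next we compute $V_m$. For $j=1$ it is the differential of $\Phi=Wh$ at $a_m$,
where $W$ and $h$ are regarded as homogeneous functions of $a$, of degrees one
and zero. A variation $\delta y$ changes $a_y$ by a function whose value at $y$
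is $-dI_N(\delta y)$. On the valley, $dh=\dot\theta\,dI_N$. Hence
\begin{equation}\label{Vm}
V_m(A)=\theta\int_{a_m>0}Av\,dx-W\dot\theta\,A(y(m)).
\end{equation}
For $j=2$ there is an error term. It comes from the part of $\Delta\setminus B$
where $a_0$ and $a_m$ have different signs. That set has volume $O(|m|)$, and
on it $a_m=O(|m|)$ and $qv=O(e^{-cN}W)$. Recall that $m^2\asymp\theta$ in this
case. Put $J=V_m(x-y(m))$ and $\vartheta=\theta+\sqrt\theta/N$. In both cases
\eqref{W} gives
\[
da_m(J)=V_m(a_m)\asymp W\theta,\qquad |J|+|V_m(1)|/N\le CW\vartheta .
\]

Differentiating the definition of $A_m$, we find
\[
V_m(\dot A_m)=\int H(\partial_m\hat x,J)\,\varphi\,d\zeta
+V_m(1)\int df_{\hat x}(n)\,\dot l_m(\zeta)\,\varphi\,d\zeta .
\]
In the first integral $\partial_m\hat x$ is bounded, and
$da_m(\partial_m\hat x)\asymp1$. In the second we integrate by parts, using
$\zeta\varphi=-\nabla\tilde\varphi$ with
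$\tilde\varphi=\frac14(\eta^2/N-|\zeta|^2)\varphi\le\varphi/N$. Split all
vectors into a multiple of $n$ and a vector tangent to the leaf. As $H\ge0$, we
obtain
\begin{align*}
V_m(\dot A_m)&\ge W\int\bigl[c\theta H_n
-C\vartheta\bigl(\sqrt{H_nH_t}+H_t\bigr)\bigr]\varphi\,d\zeta\\
&\ge W\int\bigl[\tfrac c2\theta H_n-C'(\theta+1/N)H_t\bigr]\varphi\,d\zeta .
\end{align*}
Since $\theta\le Cm_0^2$, the negative term is absorbed by half of
\eqref{gain}.
\end{proof}

Let $\cH(f)$ be the integral of the right hand side in Lemma~\ref{l:diff} over
$0<|m|<m_0$ on the chosen side. It makes sense for any convex $f$, whose
hessian is a measure. It vanishes only if $f$ is affine on the connected open
{\it tube} $\{\hat x(m,\zeta):\varphi(\zeta)>0\}$ swept out by these values of
$m$.

\begin{prop}\label{p:sides}
Let $(y,w)$ be admissible, $m_0$ small and $N$ large.
\begin{enumerate}
\item Suppose $\theta>0$ on $(0,m_1]$ and $1_{S_0}F$ is balanced. Then
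$F(1_{S_0}f)\ge0$ for all convex $f$, with equality only if $f$ is affine on
the interior of $S_0$.
\item Suppose $\theta>0$ on $[-m_1,0)$. Then for all convex $f\ge0$,
\[
F(1_{S_{-m_0}\setminus S_0}f)\ge\cH(f)-o(1)\,|F|(1_{B\setminus S_{-m_0}}f).
\]
\end{enumerate}
\end{prop}
\begin{proof}
By uniform approximation, it suffices to prove the inequalities, including the
term $\cH$, for smooth $f$. The left hand side in Lemma~\ref{l:diff} equals
$F_m(f)+\frac d{dm}[V_m(A_m)]$.

(1) Integrating over $[0,m_0]$, and using that $1_{S_0}F$ is balanced, gives
\[
F(1_{S_0}f)\ge\cH(f)+F\bigl(1_{S_{m_0}}(f-A_{m_0})\bigr).
\]
The set $S_{m_0}$ stays away from the zeros of $Q$, so $F$ is positive on it.
Let $\nu$ be the probability measure proportional to $1_{S_{m_0}}F$, and
$\bar x$ its barycentre. In the coordinates \eqref{blowup} at $y(m_0)$, $\nu$
converges, with its moments, to the product of an exponential measure on $s>0$
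and a gaussian. So in these coordinates its density is bounded below on a ball
of fixed radius about $\bar x$, with constants independent of $m_0$. Normalize
$f$ at $\bar x$. By convexity,
\[
\nu(A_{m_0})=A_{m_0}(\bar x)\le\int f(\hat x+\bar x-y(m_0))\,\varphi\,d\zeta
\le C\eta\,\nu(f),
\]
because the arguments of $f$ lie within $C\eta$ of $\bar x$ in those
coordinates. We may suppose that $\eta$ was chosen with $C\eta\le1$. Thus
$F(1_{S_0}f)\ge\cH(f)$.

If $F(1_{S_0}f)=0$, then after subtracting an affine function $f$ vanishes on
the tube, and so $f\ge0$. Then $f$ is normalized at every $y(m)$,
$0\le m\le m_0$. Lemma~\ref{l:leaf} and the positivity of $F$ on $S_{m_0}$ give
$|F|(1_{S_0}f)=0$. The analytic function $q$ is non-zero almost everywhere, so
$f=0$ on the interior of $S_0$.

(2) Integrating over $[-m_0,0]$ gives
$F(1_{S_{-m_0}\setminus S_0}f)\ge\cH(f)+V_{-m_0}(A_{-m_0})$. At $m=-m_0$ the
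number $\theta$ is bounded below. So $V_m(1)>0$ by \eqref{Vm} and \eqref{W},
and $J'=J/W$ is bounded, with $da_m(J')\ge c$. For any $t>0$, since $f\ge0$ is
convex,
\[
V_m(A_m)\ge W\int df_{\hat x}(J')\,\varphi\,d\zeta
\ge-\frac Wt\int f(\hat x-tJ')\,\varphi\,d\zeta .
\]
Fix $t$ small. Then a ball of fixed radius about $y(m)-tJ'$ lies in
$B\cap\{I_N\le I_N(y(m))-c\}$, and hence in $B\setminus S_m$. On this ball
$qv\ge e^{cN/2}W$. The integral of $f$ over the ball bounds the values
$f(\hat x-tJ')$, and (2) follows.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:main}

\subsection{A reference configuration}\label{s:reference}
Let $O=\Delta\cap\{a^1\ge0,\ a^2\ge0\}$. We have $a^j(\rho)<0$. With
Proposition~\ref{p:model}(b), this shows that $da^1$ and $da^2$ are
independent, and that $O$ has interior points but contains no zero of $Q$.
Recall that $x^j$ is the unique minimum of the convex function $I$ on
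$\{a^j\ge0\}$. So $I_*=\min_OI$ exceeds $I(x^1)$ and $I(x^2)$, and it is
attained at a point of $\Delta^0$ where $a^1=a^2=0$. Put
$\omega=I_*-I(x^1)>0$.

Fix $n$ with $da^1(n)>0$. For $y_j$ near $x^j$ and $\alpha,\beta$ near $1$, set
\begin{gather*}
a=\frac{a_{y_1}}{da_{y_1}(n)},\qquad b=a_{y_2},\qquad w=\alpha a-b,\qquad
w'=w+\beta a,\\
h_1(y)=\frac{\Psi(a_y,w)-V(a,w)(a_y)+V(a,w')(a_y)}{W(y)},\qquad
h_2(y)=\frac{\Psi(a_y,-w')}{W(y)} .
\end{gather*}
For $y$ near $x^j$, the numerator of $h_j$ differs from $F((a_y)_+)$ by
integrals over a small neighbourhood of $O$. By \eqref{tail} and \eqref{h-q},
$h_j\to Q$ near $x^j$, smoothly in all the variables.

Take $\eps=0$, $\kappa=3$ and $\alpha=\beta=1$. We impose eighteen equations on
the eighteen unknowns $(y_1,y_2,u)$:
\begin{equation}\label{reference}
\begin{gathered}
h_2(y_2)=0,\qquad dh_2(y_2)=0,\qquad dh_1(y_1)=0\ \text{ on }\ker dI_N,\\
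\theta_0=\theta_1=\theta_2=\theta_3=\theta_5=0,\qquad\theta_4=-e^{-N^2},
\end{gathered}
\end{equation}
where $\theta$ is the profile of $h_1$ based at $y_1$. The limit system has the
solution $(x^1,x^2,u^0)$, and its linearization there is invertible. Indeed,
suppose $(\dot y_1,\dot y_2,\dot u)$ is in the kernel. The variation of
$\theta_i$ is the $i$-th Taylor coefficient of $\dot Q(y(m))$ plus
$(i+1)\theta_{i+1}dI(\dot y_1)$. The equations for $\theta_0,\dots,\theta_4$
and for $h_2(y_2)$ therefore give $\dot u=0$, by
Proposition~\ref{p:model}(d). Since $\theta_6\neq0$, the equation for
$\theta_5$ gives $dI(\dot y_1)=0$. Then $\dot y_1=\dot y_2=0$ by
Proposition~\ref{p:model}(a).

So for large $N$ the system \eqref{reference} has a solution with invertible
linearization, tending to $(x^1,x^2,u^0)$. We call it the {\it reference
point}. The vanishing of the $1$-jet of $h_j$ at $y_j$ means that
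\begin{equation}\label{balanced0}
V(a,w')=0\quad(j=1),\qquad\qquad V(b,-w')=0\quad(j=2).
\end{equation}
Thus, at the reference point, $V(a,w)$, $V(a,-b)$ and $V(b,1)$ are integrals
over subsets of $\{a\ge0,\ b\ge0\}$. The pairs $(y_1,w)$, $(y_1,w')$,
$(y_1,-b)$ and $(y_2,1)$ are therefore admissible, and $h_1$ is the function
\eqref{h} of the pair $(y_1,w)$.

\subsection{Opening a crease into a fan}
In this subsection $N$ is large and fixed, and all variables are close to their
reference values. For the moment regard $a$ and $w$ as independent, with $a$ in
the affine space $\{da(n)=1\}$, which we give a euclidean metric. The hessian
of $\Psi(\cdot,w)$ at $a$ is
\[
K(\xi,\xi')=\int_{a=0,\,w>0}\xi\xi'\,qv\,\frac{dx}{da}.
\]
It is a positive multiple of the hessian of the function \eqref{h} at its base
point. At the reference point it is therefore positive semi-definite, with
kernel the tangent line to the valley. Let $\Lambda(a,w)$ be its least
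eigenvalue, and $\xi(a,w)$ a unit eigenvector. By
Proposition~\ref{p:model}(c) we can choose the sign so that
\begin{equation}\label{xi}
\xi\le-c<0\quad\text{on }\Delta\cap\{a=0\}.
\end{equation}

Consider the vector fields $X=\xi\cdot\partial_a$ and $Y=a\cdot\partial_w$. The
form $K$ is unchanged by $w\mapsto w+ta$. Hence $Y\Lambda=0$, $Y\xi=0$, and
$[X,Y]=\xi\cdot\partial_w$. It follows that
\begin{equation}\label{J}
\cJ:=YX\Lambda=-\xi\cdot\partial_w\Lambda
=\int_{a=w=0}(-\xi)^3qv\,\frac{dx}{da\wedge dw}>0,
\end{equation}
since $q>0$ near $O$. The integral shows that $Y\cJ=0$.

\begin{lemma}\label{l:profile}
Let $i\in\{3,4\}$. Let $a$ be proportional to $a_y$, and suppose that the
profile of $(y,w)$ is $O(m^i)$. Then, at $(a,w)$,
\[
\Lambda=\dots=X^{i-3}\Lambda=0,\qquad X^{i-2}\Lambda=c_iW(y)\theta_i,
\]
where $c_i>0$ is bounded above and below independently of $N$.
\end{lemma}
\begin{proof}
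Let $a(m)$ be the valley, normalized by $da(n)=1$. By \eqref{Vm},
$d\Phi(a(m))=O(m^{i-1})$, so $K\dot a=O(m^{i-2})$. Therefore
$\dot a/|\dot a|=\xi+O(m^{i-2})$, and
\[
|\dot a|^2\Lambda(a(m),w)=K(\dot a,\dot a)+O(m^{2i-4})
=\frac{d^2}{dm^2}\Phi(a(m))+O(m^{i-1}).
\]
Up to parametrization, $a(m)$ agrees with the integral curve of $X$ modulo
$O(m^{i-1})$. Since $\Phi(a(m))=W\theta/da_{y(m)}(n)$, the lemma follows.
\end{proof}

At the reference point we thus have $\Lambda=X\Lambda=0$ and $X^2\Lambda<0$.
Define
\[
\varrho=-X^2\Lambda/\cJ>0,\qquad Z=X+\varrho Y .
\]
Then $Z\Lambda=X\Lambda$ and $Z(X\Lambda)=0$. So the flow of $Z$ preserves the
set $\{\Lambda=X\Lambda=0\}$.

Return to $w=\alpha a-b$. Let $(a_s,w_s)$ now denote the trajectory of $Z$
starting at $(a,w)$, so that $\partial_sa_s=\xi$ and
$\partial_sw_s=\varrho a_s$. Given a small $\delta$, put
$w_+=w_\delta+\beta a_\delta$. We impose sixteen equations:
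\begin{equation}\label{system}
\begin{gathered}
V(a_\delta,w_+)=0,\qquad V(-a,-b)=0,\\
\theta_2=\theta_3=0\quad\text{for the profile of }(y_1,w).
\end{gathered}
\end{equation}
When $\delta=0$ we have $V(a,w')+V(b,-w')+V(-a,-b)=0$, because $F$ is balanced.
So the first line is then linearly equivalent to \eqref{balanced0}. Moreover
the profile of $(y_1,w)$ equals that of $h_1$ wherever $V(a,w')=0$. Hence the
reference point, with $\delta=0$, solves \eqref{system}. At that point, the
differentials of \eqref{system} in $(y_1,y_2,u)$ span the same space as those
of the equations \eqref{reference} other than $\theta_4$ and $\theta_5$. In
particular they are independent.

There are $23$ variables $(y_1,y_2,u,\eps,\kappa,\alpha,\beta,\delta)$. So near
the reference point the solutions of \eqref{system} form a manifold of
dimension $7$, on which $\eps$ and $\delta$ have independent differentials.

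Take a solution with $\delta>0$, and define
\[
f_0=b+\max\Bigl(0,\ -b,\ \max_{0\le s\le\delta}w_s,\ w_+\Bigr).
\]
By \eqref{xi}, for each $x\in\Delta$ the function $s\mapsto a_s(x)$ has at most
one zero, and is decreasing there. Also $w_0=-b+\alpha a_0$,
$\partial_sw_s=\varrho a_s$ and $w_+=w_\delta+\beta a_\delta$. It follows that,
up to a null set, $\Delta$ is the disjoint union of the following convex sets:
\begin{align*}
C_0&=\{a<0,\ b<0\},&&\text{where }f_0=0;\\
L_s&=\{a_s=0,\ w_s>0\},\quad0\le s\le\delta,&&\text{where }f_0=b+w_s;\\
C_1&=\{a_\delta>0,\ w_+>0\},&&\text{where }f_0=b+w_+;\\
C_2&=\{f_0=b>0\}.
\end{align*}
For $0<s<\delta$, the function $f_0$ is differentiable along $L_s$, with
tangent function $b+w_s$. These functions are all different, since
$\varrho>0$. So {\it $f_0$ is not piecewise linear}.

The restriction of $F$ to the fan $\bigcup L_s$ is $\int_0^\delta F^s\,ds$,
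where $F^s=|\xi|qv\,dx/da_s$ on $L_s$. By Lemma~\ref{l:profile} the trajectory
starts in $\{\Lambda=X\Lambda=0\}$, and so stays there. Thus $K\xi=0$, which
says that {\it every $F^s$ is balanced}. The restrictions of $F$ to $C_0$ and
$C_1$ are balanced by \eqref{system}. Hence so is its restriction to $C_2$.

\subsection{Positivity}

\begin{prop}\label{p:positive}
If $N$ is large, then every solution of \eqref{system} with $\delta>0$ which is
close enough to the reference point has the following property: $F(f)\ge0$ for
all convex $f$, with equality exactly when $f-tf_0$ is affine for some
$t\ge0$.
\end{prop}
\begin{proof}
It suffices to consider a sequence of solutions with $N\to\infty$, each as
close to its reference point as we wish. In particular the pairs used below are
admissible, by \S\ref{s:reference}. We show that on each piece the integral of
a convex function is non-negative, and is zero only if the function is affine
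on that piece.

\smallskip
{\it The leaves.} Since $K\xi=0$, the measure $F^s$ is a positive multiple of
the leaf measure at $m=0$ for the pair defined by $(a_s,w_s)$. It is balanced,
so the assertion follows from Lemma~\ref{l:leaf}.

\smallskip
{\it The sign of the profiles.} Let $\theta^+$ and $\theta^-$ be the profiles
of the pairs defined by $(a_\delta,w_+)$ and $(a,-b)$. These pairs are obtained
from points of the trajectory by flowing along $Y$ for times $\beta$ and
$-\alpha$. So $\Lambda=0$ at both, whence $\theta_2^\pm=0$. By \eqref{J},
$X\Lambda$ equals $\beta\cJ$ at the first and $-\alpha\cJ$ at the second.

Fix $0<\eta<\omega/5$. Restrict the integral \eqref{J} to a small neighbourhood
of the point where $I_*$ is attained. This gives $\cJ\ge e^{-N(I_*+\eta/2)}$.
By Lemma~\ref{l:profile} and \eqref{W},
\[
\pm\theta_3^\pm\ge e^{-N(\omega+\eta)} .
\]
At the reference point, the functions \eqref{h} of the two pairs differ from
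$h_1$ only by integrals over sets approaching $O$, divided by $W$. So
\eqref{tail} and \eqref{reference} give
\[
|\theta_4^\pm|+|\theta_5^\pm|\le e^{-N(\omega-\eta)} .
\]
Finally, by Proposition~\ref{p:model}(a), the sixth derivatives of $\theta^\pm$
are bounded below by a positive constant on a fixed interval $[-m_1,m_1]$. For
$0<\pm m\le m_1$, Taylor's formula and the arithmetic--geometric mean
inequality now yield
\begin{align*}
\theta^\pm(m)&\ge e^{-N(\omega+\eta)}|m|^3-e^{-N(\omega-\eta)}m^4+cm^6\\
&\ge\bigl(c'e^{-2N(\omega+\eta)/3}-e^{-N(\omega-\eta)}\bigr)m^4>0 .
\end{align*}

\smallskip
{\it The cells $C_1$ and $C_2$.} Apply Proposition~\ref{p:sides}(1). For $C_1$
use $j=1$ and the profile $\theta^+$. For $C_2$ use $j=2$ and the pair
$(y_2,1)$; near $x^2$ we have $a<0$, so there $C_2$ agrees with $\{b>0\}$.

\smallskip
{\it The cell $C_0$.} Normalize $f$ at $\rho^N$. Let $T_1$ and $T_2$ be the
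sets $S_{-m_0}\setminus S_0$ for the pairs $(y_1,-b)$ and $(y_2,1)$. Up to null
sets they lie in $C_0$. They are disjoint, because $T_1$ is close to
$\{a^1=0\}$ and $T_2$ is close to $x^2$. The set
$S=C_0\setminus(T_1\cup T_2)$ contains a fixed neighbourhood of $\rho$, and
stays away from $x^1$ and $x^2$. It also contains the two sets
$B\setminus S_{-m_0}$. Lemma~\ref{l:centre} and Proposition~\ref{p:sides}(2)
give
\[
F(1_{C_0}f)\ge(c-o(1))|F|(1_Sf)+\cH_1(f)+\cH_2(f)\ge0 .
\]
Suppose equality holds. Then $f$ is affine on the two tubes. The same
inequality with $m_0/2$ in place of $m_0$ shows that $f$ vanishes on $S$ and on
an open part of each tube. So $f$ vanishes on the tubes, and Lemma~\ref{l:leaf}
shows that it vanishes on $T_1\cup T_2$.

\smallskip
{\it The equality case.} We have shown that $F\ge0$ on convex functions. Since
the pieces are balanced, $F(f_0)=0$. Conversely, if $F(f)=0$, then $f$ is
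affine on each $C_j$ and, by continuity, on each $L_s$. Subtract an affine
function so that $f=0$ on $C_2$. The edge $\{a_s=w_s=0\}$ of $L_s$ lies in the
closure of $C_2$. Hence $f=t(s)w_s$ on $L_s$, for a Lipschitz function $t$.
Where $t'(s)$ exists,
\[
df=t\,dw_s-t'\,(w_s/\xi)\,da_s\qquad\text{on }L_s\cap\Delta^0 .
\]
A convex function which is affine on a relatively open convex set has the same
supporting functions at all points of that set. So $t'w_s/\xi$ is constant on
$L_s$. It tends to zero at the edge, and therefore $t'=0$. Thus $f=t(f_0-b)$ on
the fan and on $C_2$. Each of $C_0$ and $C_1$ has two facets in the closure of
these sets, so the equality holds on $\Delta$. Convexity gives $t\ge0$.
\end{proof}

\subsection{Openness and conclusion}\label{s:open}
Fix a large $N$. Let $\mathcal Z$ be the $7$-manifold of solutions with
$\delta>0$ in a small neighbourhood of the reference point. By
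Lemma~\ref{l:centre} with $S=\Delta$, we may assume that $F_{u,\eps,0}$
satisfies the inequality of Theorem~A for all $(u,\eps)$ which occur.

We claim that the projection $\mathcal Z\to\R^7$ to the variables $(u,\eps)$ is
injective. For $0\le\kappa'<\kappa$, the measure $F_{u,\eps,\kappa'}$ is a
convex combination of $F_{u,\eps,0}$ and $F_{u,\eps,\kappa}$, with positive
weight on the former. So at a point of $\mathcal Z$,
\begin{equation}\label{below}
F_{u,\eps,\kappa'}\text{ satisfies the inequality of Theorem~A for all }
0\le\kappa'<\kappa .
\end{equation}
Since $F_{u,\eps,\kappa}(f_0)=0$, it follows that $(u,\eps)$ determines
$\kappa$. By Proposition~\ref{p:positive}, it then determines $f_0$ up to scale
and affine functions, and hence the cells $C_j$. The facets of $C_0$ determine
$y_1$ and $y_2$, and so $a$ and $b$. The conditions $f_0=0$ on $C_0$ and
$f_0=b$ on $C_2$ now fix $f_0$. The jump of $df_0$ across $L_0$ gives $\alpha$,
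and so the trajectory. Finally $C_1$ and $f_0|_{C_1}$ give $\delta$ and
$\beta$. This proves the claim.

By invariance of domain, the image of $\mathcal Z$ is open, and on it
$\kappa=\kappa_0(u,\eps)$ is a continuous positive function. The image contains
points with $\eps=0$, since $d\eps$ and $d\delta$ are independent at the
reference point. So it contains a set $U\times[0,\eps_1]$, with $\eps_1>0$ and
$U$ open and non-empty in $\{u(\rho)=0\}$. The cone in Theorem~\ref{th:main} is
\[
\{\mu=\bar\mu-Du:\ \bar\mu\in\R,\ D>0,\ u\in U\}.
\]
Fix such a $\mu$, and put $\kappa(\eps)=(2\g-2)\eps^3/(DN^2)$, as in
\eqref{scaling}. If $\g$ is large, then $\kappa(\eps_1)>\kappa_0(u,\eps_1)$.
Let $\eps_0$ be the least positive solution of
$\kappa(\eps)=\kappa_0(u,\eps)$, and put $k_0=\bar\mu+D/\eps_0$. Since
$1+\eps_0u>0$, we have $k_0>\max\mu_i$.

Proposition~\ref{p:positive} is assertion (2) of the theorem. In particular
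$\Omega_{k_0}$ is not extremal, by Theorem~A. For $k>k_0$ we have
$\kappa(\eps)<\kappa_0(u,\eps)$, and $\Omega_k$ is extremal by \eqref{below}
and Theorem~A. \qed

\section{Proof of Theorem~\ref{th:K}}

The momentum polytope is now the simplex $\Delta'\subset\R^r$, and \eqref{Fk}
becomes
\[
\cF'_k(f)=\int_{\partial\Delta'}fp\,d\sigma-\int_{\Delta'}f\,(2\g-2+Lp)\,dx .
\]

\begin{lemma}\label{l:lift}
The functional $\cF'_{k_0}$ is non-negative on convex functions, and positive
on piecewise linear convex functions which are not affine. It vanishes on the
pullback of $f_0$.
\end{lemma}
\begin{proof}
Write the coordinates on $\Delta'$ as $x_iz_{ij}$, where $x\in\Delta$ and $z_i$
lies in the simplex $\Delta_i\subset\R^{r_i}$. On $\Delta_i$, integration by
parts gives
\[
\mathcal G_i(f):=\int_{\partial\Delta_i}f\,d\sigma-r_i(r_i-1)\int_{\Delta_i}f\,dz_i
=\int_{\Delta_i}\sum_{j<j'}z_{ij}z_{ij'}(\partial_j-\partial_{j'})^2f\,dz_i
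\]
for smooth $f$. So $\mathcal G_i\ge0$ on convex functions, with equality only
on affine ones. Let $\bar f(x)$ be the average of $f$ over all the $z_i$; it is
convex if $f$ is. The volume form of $\Delta'$ is $v\,dx\,dz$, and on the facet
$z_{ij}=0$ the boundary measure acquires a factor $1/x_i$. Therefore
\[
\cF'_k(f)=c\,\cF_k(\bar f)+\sum_i\int\mathcal G_i(f)\,\frac{pv}{x_i}\,dx
\prod_{i'\ne i}dz_{i'},\qquad c=\prod\operatorname{vol}\Delta_i .
\]
(The right hand side annihilates affine functions, so $L$ is the same as in
\eqref{Fk}.) This proves the first and last assertions.

Suppose $f$ is piecewise linear and convex, with $\cF'_{k_0}(f)=0$. Then $f$ is
affine in each $z_i$ separately. So $\bar f$ is the restriction of $f$ to the
affine section $z_{ij}=1/r_i$. It is therefore piecewise linear, and hence
affine by Theorem~\ref{th:main}. Normalize $f$ at an interior point of the
section. Then $\bar f=0$, and so $f=0$.
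\end{proof}

By Theorem~A, $\Omega_{k_0}$ is not extremal. We bound the relative
Donaldson--Futaki invariant $DF_\T$ by counting weights, in the manner of Ilten
and S\"u\ss~\cite{IS}.

The invariant and the norm of a $\T$-invariant K\"ahler test configuration can
be computed on a smooth equivariant K\"ahler model dominating
$M\times\mathbb P^1$. They are given there by intersection numbers and
integrals of hamiltonians~\cite{Der}, and are continuous in the cohomology
class. The model has $h^{2,0}=0$. So it is projective, and the given class is a
limit of relatively ample rational classes, restricting to $\Omega_k/2\pi$ with
$k\to k_0$. We first consider such a rational class.

For divisible $j$, the space of sections of the $j$-th power of the
polarization is the sum of the weight spaces $H^0(\Sigma,\mathcal L_{j,x})$.
Here $x\in\Delta'\cap j^{-1}\Z^r$ and $\deg\mathcal L_{j,x}=jp(x)$. The
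filtration of a normal ample test configuration is cut out by the finitely many
valuations attached to the components of its central fibre~\cite[\S5]{BHJ}.
These valuations are $\T$-invariant. Consequently a section $\phi$ of weight
$x$ has level at least $jt$ if and only if
\[
jl_\alpha(x)+c_\alpha\operatorname{ord}_{P_\alpha}\phi\ge jt
\quad\text{for all }\alpha .
\]
Here the points $P_\alpha\in\Sigma$ and the rational numbers $c_\alpha\ge0$
depend only on the model. The rational affine functions $l_\alpha$ depend
continuously on the class.

Fix a very negative integer $t_0$, and put
\begin{gather*}
d(x,t)=p(x)-\sum_P\ \max_{P_\alpha=P,\ c_\alpha>0}
\bigl((t-l_\alpha(x))/c_\alpha\bigr)_+,\\
\square=\{(x,t):x\in\Delta',\ t\ge t_0,\ d(x,t)\ge0,\
t\le l_\alpha(x)\text{ whenever }c_\alpha=0\}.
\end{gather*}
For $s\in[0,1]$, let $\tau_s(x)$ be the largest $t$ with $(x,t)\in\square$ and
$d(x,t)\ge sp(x)$. It is the minimum of finitely many affine functions of $x$,
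whose coefficients depend continuously on $s$ and on the class. Put
$f=-\tau_0$ and $\tilde f=-\int_0^1\tau_s\,ds$. Both are convex,
$f\le\tilde f$, and $f$ is piecewise linear.

Let $(x,t)$ be a point of $\square$ with coordinates in $j^{-1}\Z$. By
Riemann--Roch, the sections of weight $x$ and level at least $jt$ form a space
of dimension $jd(x,t)+O(1)$. This dimension is at most $jd(x,t)+1-\g$, except
at the $O(j^{r-1})$ points where $jd\le C$. Above $\square$ the space is zero.
It follows that the limit distribution of weights and levels is the image of
$p\,dx\,ds$ under $(x,s)\mapsto(x,\tau_s(x))$.

The total weight $b_0j^{r+1}+b_1j^r+O(j^{r-1})$ is the sum of these dimensions
over $t>t_0$, plus $jt_0$ times the dimension of the space of all sections. The
two-term Euler--Maclaurin formula on $\square$ gives
$b_0=-\int\tilde fp\,dx$ and
\[
b_1\le-\frac12\int_{\partial\Delta'}\tilde fp\,d\sigma+(\g-1)\int_{\Delta'}f\,dx
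+\frac12\Bigl(\int_{\rm top}d\,d\sigma-\int_{\Delta'}p\,dx\Bigr).
\]
The last bracket is non-positive, since $d\le p$ and $d\sigma\le dx$ on the top
facets of $\square$. Up to a positive normalizing factor, $DF_\T$ is $-2b_1$
plus the pairing of the levels with an affine function of the weights. That
affine function is determined by the vanishing of $DF_\T$ on product
configurations. Thus $DF_\T=-2b_1-\int\tilde fLp\,dx$, and
\[
DF_\T\ge\cF'_k(\tilde f)+(2\g-2)\int_{\Delta'}(\tilde f-f)\,dx .
\]

By continuity this inequality holds for the original class, with $k=k_0$. So
does the computation of norms from the limit distribution. By
Lemma~\ref{l:lift}, $DF_\T\ge0$. If $DF_\T=0$, then $\tilde f=f$, so
$\tau_s=-f$ for all $s$. Moreover $\cF'_{k_0}(f)=0$, so the piecewise linear
function $f$ is affine. The level is then an affine function of the weight, and
the projection orthogonal to $\T$ has norm zero. \qed

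\section{Further observations}\label{s:further}

For $\ell=1$, functions with a single crease detect every unstable
class~\cite{ACGT0}. On the manifolds of Theorem~\ref{th:main} no bound on the
number of creases suffices, even for polarizations.

\begin{cor}
Let $M$ be as in Theorem~\textup{\ref{th:main}}. For every $n$ there is a
rational $k$ with the following property: $\cF_k$ is negative on some rational
piecewise linear convex function, but is positive on every non-affine maximum
of $n$ affine functions.
\end{cor}
\begin{proof}
In the notation of \S\ref{s:open}, let $\eps'$ be the infimum of the
$\eps\in(0,\eps_1)$ with $\kappa(\eps)>\kappa_0(u,\eps)$, and let $k'$ be the
corresponding value of $k$. Assertion (2) of Theorem~\ref{th:main} holds at
$k'$. Choose rational $k_j\to k'$ for which $\kappa>\kappa_0$. Since $F$ is
affine in $\kappa$, each $\cF_{k_j}$ is negative on the corresponding $f_0$,
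and hence on a rational piecewise linear approximation to it.

Suppose that for every $j$ there is a non-affine maximum $f_j$ of $n$ affine
functions with $\cF_{k_j}(f_j)\le0$. Normalize $f_j$ at $\rho$, and scale it so
that $|\cF_{k_j}|(f_j)=1$. The measures $\cF_{k_j}$ are positive on a fixed
neighbourhood of $\partial\Delta$. As in Lemma~\ref{l:gauss}, a subsequence
converges on $\Delta^0$ to a non-zero normalized $f$ with $\cF_{k'}(f)\le0$.
The limit is again a maximum of at most $n$ affine functions, contradicting
(2).
\end{proof}

We do not know whether the Conjecture can fail with fewer than seven distinct
slopes, or in a rational class.

\end{document}
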